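\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cQ}{{\mathcal{Q}}}
\newcommand{\cR}{{\mathcal{R}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
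\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{The kernel of the map from residual to automorphic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For any semisimple group over $\Q$ and any coefficient system, we determine in every degree which cohomology classes of the residual spectrum vanish in automorphic cohomology. The cohomology of a Vogan--Zuckerman module is that of a compact symmetric space. Each nonzero constant term singles out a symmetric subspace, and the classes which vanish are those dual to cycles in these subspaces. Nothing is assumed about the cuspidal support or the archimedean component. Mundy's vanishing theorem and Franke's description of the kernel of the Borel map are special cases. We also describe the interior cohomology, and we exhibit a residual class for $Sp_6$ which survives exactly when a central $L$-value vanishes.
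\end{abstract}

\section*{Introduction}

Let $\cG$ be a connected semisimple group over $\Q$ and let $E$ be an irreducible algebraic representation of $\cG(\C)$. A nonzero cuspidal class stays nonzero in the cohomology of $\cG$, but a residual class need not. The purpose of this paper is to say exactly which residual classes are lost.

Write $\mf g$ for the complexified Lie algebra of $\cG$, write $K$ for the identity component of a maximal compact subgroup of $\cG(\R)$, and put $n=\dim\cG(\R)/K$. Let $\cA$ be the space of automorphic forms whose generalized infinitesimal character is that of $E$, and let $\cA^2\subset\cA$ consist of the square integrable ones. We study the map
\[
j:\cH^*=H^*(\mf g,K;\cA^2\otimes E^\vee)\longrightarrow H^*(\cG,E^\vee)=H^*(\mf g,K;\cA\otimes E^\vee).
\]
By Franke \cite[Theorem 18]{Fr98}, the target is the cohomology of the tower of locally symmetric spaces of $\cG$.

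Mundy \cite{Mu} recently computed $j$ on the residues of Eisenstein series induced from a cuspidal representation $\pi$ of a maximal parabolic subgroup $\cP=\cM\cN$. He assumes that $\cP$ stays maximal over $\R$, that $\cG(\R)$ and $\cM(\R)$ have discrete series, that $\pi_\infty$ is in the discrete series, that the pole is at one particular point, and that the residue is cohomological. The cohomology then lies in degrees $\frac n2\pm1$, and $j$ is injective in the lower degree and zero in the upper one. We remove all of these hypotheses, including the maximality of $\cP$. The general answer needs some notation.

The $(\mf g,K)$-module $\cA^2$ is a direct sum of Vogan--Zuckerman modules $X=A_{\mf q}(\lambda)$. Write $\mf q=\mf l\oplus\mf u$, let $Y_X$ be the compact dual of the symmetric space of the Levi factor $\mf l$, and define $R=R_X$ by $2R+\dim Y_X=n$. Then
\[
\cH^q=\bigoplus_X\Hom_{\mf g,K}(X,\cA^2)\otimes H^{q-R}(Y_X).
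\]
A \emph{boundary type} is a pair $(\cP,\chi)$, where $\cP$ is a maximal parabolic $\Q$-subgroup and $\chi$ is an infinitesimal character of its Levi subalgebra $\mf m_\cP$ lying over that of $E$. There are finitely many up to conjugacy. For $\phi\in\cA$ let $\phi_{\cP,\chi}$ be the $\chi$-component of the normalized constant term of $\phi$ along $\cP$. Put
\[
\cA^2(\cP,\chi)=\{\phi\in\cA^2:\phi_{\cP,\chi}=0\}^\perp\subset\cA^2 .
\]
The sum of these subrepresentations is the residual part of $\cA^2$.

The Langlands parameter of $X$ gives a representative $\gamma\in\mf h^*$ of its infinitesimal character, where $\mf h$ is a maximally split Cartan subalgebra of $\mf l$. Conjugate $\mf m_\cP$ under $\cG(\C)$ so that it contains $\mf h$ and $\chi$ is represented by $\gamma$. The resulting subalgebra is unique because $\gamma$ is regular. Let $\mf l(\cP,\chi)$ be its intersection with $\mf l$. When $X$ occurs in $\cA^2(\cP,\chi)$, we will see that this is the Levi factor of a proper real parabolic subalgebra of $\mf l$. It therefore defines a compact symmetric subspace $Y_X(\cP,\chi)\subsetneq Y_X$. Let
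\[
\Cyc_X(\cP,\chi)\subset H^*(Y_X)
\]
be the space of classes which are Poincar\'e dual to cycles contained in $Y_X(\cP,\chi)$.

\begin{introthm}\label{A}
For every $\cG$ and $E$,
\[
\ker j=\bigoplus_X\ \sum_{(\cP,\chi)}\Hom_{\mf g,K}\bigl(X,\cA^2(\cP,\chi)\bigr)\otimes\Cyc_X(\cP,\chi).
\]
In particular, on any copy of $X$ in the residual spectrum, $j$ is zero in the top degree $n-R$ and injective in the bottom degree $R$.
\end{introthm}

For an irreducible $\Pi\subset\cA^2$ of multiplicity one, this says that a class vanishes if and only if it is dual to a sum of cycles lying in those $Y_X(\cP,\chi)$ for which $\Pi_{\cP,\chi}\neq0$. The list of nonzero constant terms is the only global input. It cannot be dispensed with: in Example \ref{exsp6} we give residual representations of $Sp_6$, attached to modular forms, having a class in middle degree which survives if and only if the central $L$-value of the modular form is zero.

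When the cuspidal support is on a maximal parabolic subgroup there is only one constant term, and the answer is purely archimedean.

\begin{introthm}\label{B}
Let $\cP=\cM\cN$ be any maximal parabolic $\Q$-subgroup and $\pi$ any unitary cuspidal representation of $\cM(\A)$, trivial on the connected $\Q$-split center. Let $\mc L\subset\cA^2$ be the space of residues of the Eisenstein series of $\pi$ at a point $s_0>0$ where the infinitesimal character is that of $E$. Let $X$ occur in $\mc L$.
\begin{enumerate}
\item On $\Hom(X,\mc L)\otimes H^*(Y_X)$, the kernel of $j$ is $\Hom(X,\mc L)\otimes\Cyc_X(\overline\cP,\chi)$. Here $\overline\cP$ is opposite to $\cP$ and $\chi$ is the infinitesimal character of $\pi_\infty\otimes\delta_\cP^{s_0}$.
\item Write $H^*(Y_X)=H^*(Y')\otimes\ext\mf z^*$, where $Y'$ belongs to $[\mf l,\mf l]$ and $\mf z$ is the split center of $\mf l$. If $\pi_\infty$ is tempered, then $\Cyc_X(\overline\cP,\chi)=H^{\mathrm{top}}(Y')\otimes\ext\mf z^*$.
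\item If $\pi_\infty$ is tempered and $\cG(\R)$ has discrete series, then on this summand $j$ is zero in degree $n-R$ and injective in every other degree.
\end{enumerate}
\end{introthm}

Mundy's hypotheses force $Y_X$ to be a $2$-sphere, so that ``top degree'' and ``above the middle'' mean the same thing. Part (c) shows that the first of these is the one which generalizes.

Theorem \ref{A} comes from a criterion in terms of differential forms. For $\eta\in\cH^*$, let $\kappa_{\cP,\chi}\eta$ be the form obtained from $\eta_{\cP,\chi}$ by projecting to the summand of Kostant's $H^*(\mf n_\cP,E^\vee)$ which matches $\chi$ (see Section \ref{secproj}). Let $\cH_0\subset\cH^*$ be the common kernel of the $\kappa_{\cP,\chi}$. We ask that these forms vanish identically, which is stronger than asking that they be exact on the boundary faces.

\begin{introthm}\label{C}
\begin{enumerate}
\item The kernel of $j$ is the annihilator of $\cH_0$ for the intersection pairing on $\cH^*$.
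\item It is spanned by residues $\Res_{s=0}\Eis(d\log\delta_\cP\wedge\beta,s)$, where $\cP$ is maximal and $\beta$ is a square integrable harmonic form on the boundary face of $\cP$. The constant Laurent coefficient of $\Eis(\beta,s)$ is a primitive of such a residue.
\item The space $\cH_0$ is the harmonic projection of the cohomology with compact supports, and $j(\cH_0)$ is the interior cohomology.
\end{enumerate}
\end{introthm}

The proofs have three parts. First, we show that the archimedean Langlands parameter of a constituent of $\cA^2$ is inherited from its cuspidal support (Theorem \ref{thmstructure}). A bound on $K$-types then identifies $\kappa_{\cP,\chi}$ with restriction from $Y_X$ to $Y_X(\cP,\chi)$. Second, the same bound confines the cuspidal constant terms of a square integrable form to a convex cone. This lets us show that the residues in Theorem \ref{C}(b) are square integrable, although $\beta$ need not be cuspidal. Third, we prove a Stokes formula for automorphic forms. The cone leaves only one boundary face contributing to it, and this shows that the residues exhaust the kernel. We use no classification of the discrete spectrum, and $L$-functions appear only in the last example.

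\subsection*{Previous results}

The closest results are Mundy's theorem and Franke's determination of the kernel of $j$ on the constant functions \cite{Fr08}. Franke's answer is in terms of the compact duals of Levi subgroups, and it is the model for the statement of Theorem \ref{A}. Both authors also compute the whole summand of automorphic cohomology containing the classes they consider. We do not attempt that here.

Vanishing for $SO(n,1)$ is due to Rohlfs and Speh \cite{RS87}, and nonvanishing of residual classes in the lowest degree goes back to their paper \cite{RS11}. Grobner \cite{Gr13} describes $j$ for general groups below an explicit degree. More recently \cite{Gr26} he has proved injectivity in one explicit degree for residues on unitary groups supported on maximal parabolic subgroups. Grbac and Grobner \cite{GG} treat $Sp_4$ over totally real fields. Deng \cite{De} bounds the degrees in which each cuspidal support contributes to the cohomology of $Sp_{2n}(\mathbb Z)$.

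Several of our tools are adapted from earlier work. The argument with $K$-types is that of Vogan and Zuckerman \cite{VZ}. Lemma \ref{lemconvex}(a) is a form of the lemma of Langlands which underlies Franke's filtration. Passing to the discrete spectrum of a maximal Levi subgroup is the method of M{\oe}glin \cite{Mo} for classical groups. Eisenstein primitives occur in the work of Harder and in \cite{Mu}. The forms built in Section \ref{secstokes} are a variant of the special differential forms of Goresky, Harder and MacPherson \cite{GHM}.

\subsection*{Notation and conventions}

Groups over $\Q$ are calligraphic and real groups are Roman. Fraktur letters denote complexified Lie algebras, except that $\mf a_\cM$ and $\mf a_\cP$ are the usual real vector spaces. We use an invariant form to identify these with their duals. Parabolic induction is normalized, $\delta_\cP$ is the modulus character, and $\rho(\cdot)$ is a half sum of roots. Contraction with a vector $a$ is written $\iota_a$. With $\mf g=\mf k\oplus\mf p$ the Cartan decomposition, the complex computing $H^*(\mf g,K;V\otimes E^\vee)$ is
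\[
C^*(V)=\Hom_K(\ext^*\mf p\otimes E,V).
\]
Its differential is zero if $V$ is unitary with the infinitesimal character of $E$ \cite[II.3.1]{BW}. Thus $\cH^*=C^*(\cA^2)$.

\tableofcontents

\section{The Hilbert modular case}

We illustrate the method with a classical case, due to Harder \cite{Ha}. Let $\cG$ be the restriction of scalars of $SL_2$ from a totally real field of degree $g$, and consider the constant functions. Here $Y_X=(S^2)^g$. A basis of its cohomology is given by the products $\xi_J=\prod_{i\in J}\xi_i$, where $\xi_i=y_i^{-2}dx_i\wedge dy_i$ and $J\subset\{1,\dots,g\}$.

If $i\in J$, then $y_i^{-1}dx_i\wedge\xi_{J\setminus\{i\}}$ is a bounded primitive of $\xi_J$ near a cusp. After cutting off these primitives, we can replace $\xi_J$ by a compactly supported closed form without changing its pairings with the other $\xi_{J'}$. An exact combination of the $\xi_{J'}$ must pair to zero with all of these forms. Hence it is a multiple of the volume form.

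Conversely, let $\beta$ be the volume form of the cross sections of the cusps, and put $y=y_1\cdots y_g$. From $d(y^s\beta)=s\,y^s\,d\log y\wedge\beta$ we get
\[
d\Eis(\beta,s)=s\Eis(d\log y\wedge\beta,s).
\]
The series on the right has a simple pole at $s=0$, whose residue is a nonzero multiple of the volume form. Comparing constant Laurent coefficients shows that the volume form is exact.

In higher rank the local primitives must be patched along the corners, the form $\beta$ is no longer cuspidal, and we have no formula for the residue. The rest of the paper deals with these points.

\section{The archimedean place}\label{secreal}

\subsection{Setup: Langlands pairs}\label{secpairs}

In this section $G$ is the identity component of the real points of a connected reductive group, $\theta$ is a Cartan involution and $K=G^\theta$. The representation $E$ of $G$ is irreducible and finite dimensional, with real infinitesimal character. A \emph{parabolic} $Q=MN$ will mean the identity component of a parabolic subgroup, with $M$ stable under $\theta$. Put $K_M=K\cap M$, $\mf p_M=\mf p\cap\mf m$ and $\rho_Q=\rho(\mf n)$. We identify the $K_M$-modules $\mf p=\mf g/\mf k$ and $\mf p_M\oplus\mf n$. All infinitesimal characters, for $G$ or for $M$, are assumed to lie over that of $E$. In particular they are regular and integral for $\mf g$.

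We recall Kostant's theorem \cite{Ko}. For each such infinitesimal character $\chi$ of $\mf m$, there is a unique irreducible $\mf m$-submodule
\[
F_\chi\subset\ext\mf n\otimes E
\]
such that $F_\chi\otimes e^{-\rho_Q}$ has infinitesimal character $\chi$. Order the roots of $\mf g$ by a representative of $\chi$. Then the highest weight vector of $F_\chi$ is the wedge of the positive root vectors in $\mf n$, tensored with the highest weight vector of $E$. The homology differential $\partial$ kills each $F_\chi$, and the sum $F'$ of the remaining isotypic components is an acyclic subcomplex.

Let $\mf h=\mf t\oplus\mf a$ be a $\theta$-stable real Cartan subalgebra, with split part $\mf a$, and let $\gamma\in\mf h^*$. A \emph{standard module} for $(\mf h,\gamma)$ is a module $\Ind_{P_1}^G(\delta\otimes e^{\gamma|_{\mf a}})$. Here $P_1$ is a full parabolic subgroup with split component $\mf a$, and $\delta$ is a discrete series with Harish-Chandra parameter $\gamma|_{\mf t}$. Call a root $\alpha$ positive if $\langle\gamma,\alpha\rangle>0$, and put
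\[
\Psi=\{\alpha:\ \alpha>0,\ \theta\alpha<0\}.
\]
If $\alpha\in\Psi$, then $2\langle\gamma|_{\mf a},\alpha\rangle=\langle\gamma,\alpha-\theta\alpha\rangle>0$. If $\mf m\supset\mf h$, we write $\Psi_M$ for the roots of $\mf m$ in $\Psi$. We need three standard facts.
\begin{enumerate}[label=(L\arabic*)]
\item Every irreducible $(\mf g,K)$-module $X$ embeds in a standard module with $\gamma|_{\mf a}$ weakly antidominant for $P_1$, and $X$ determines $(\mf h,\gamma)$ up to $K$-conjugacy \cite[\S6.6]{Vo}. We call $(\mf h,\gamma)$ \emph{the pair} of $X$ and put $\|X\|=\|\gamma|_{\mf a}\|$.
\item An irreducible subquotient $X$ of any standard module for $(\mf h,\gamma)$ either has this pair or satisfies $\|X\|<\|\gamma|_{\mf a}\|$ \cite[IV.4.13]{BW}.
\item If $\Psi$ is empty, the standard modules for $(\mf h,\gamma)$ are irreducible. The same is true for the (possibly disconnected) Levi subgroups of $G$ \cite[Theorem 6.19]{SV}.
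\end{enumerate}

\subsection{Setup: Unitary modules}\label{secunitary}

Say that an irreducible $X$ is \emph{essentially unitary with exponent $\nu$} if $\nu$ is a real character of $\mf g$ and $X\otimes e^{-\nu}$ is unitary. By Salamanca-Riba \cite{SR}, such an $X$ is a module $A_{\mf q}(\lambda)$. Here $\mf q=\mf l\oplus\mf u$ is $\theta$-stable, and $\lambda$ is the character of $\mf l$ on the line $E^{\mf u}=\C e$. Shrinking $\mf q$ if necessary, we assume that $\mf l$ has no compact simple ideal.

By \cite[Theorem 6.16]{VZ}, the pair of $X$ can be chosen as follows. The algebra $\mf h$ is maximally split in $\mf l$, the roots of $\mf u$ are positive, and the positive nonimaginary roots of $\mf l$ are those of an Iwasawa nilradical. These last roots therefore make up $\Psi$. So $\mf l$ is generated by $\mf h$ and the root spaces for $\pm\Psi$, and its imaginary roots are compact. In particular \emph{the pair determines $\mf q$ and $X$}. Moreover
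\begin{equation}\label{eqgamma}
\lambda|_{\mf a}=\nu,\qquad \gamma|_{\mf a}=\nu+\rho(\Psi).
\end{equation}

Let $x\in\mf t$ be dual to $\rho(\mf u)$, so that $\ad x$ is zero on $\mf l$ and positive on $\mf u$. The lowest $K$-type $V_\mu$ of $X$ occurs once and has highest weight $\mu=\lambda+2\rho(\mf u\cap\mf p)$. The highest weights of the other $K$-types are obtained from $\mu$ by adding weights of $\mf u\cap\mf p$ \cite[Theorem 5.3]{VZ}. The largest eigenvalue of $x$ on $V_\mu$ is $\mu(x)$, and its eigenspace is a line $\C v$. The largest eigenvalue of $x$ on $\ext\mf p\otimes E$ is also $\mu(x)$, with eigenspace
\begin{equation}\label{eqtop}
\mathbf u\wedge\ext(\mf l\cap\mf p)\otimes e .
\end{equation}
Here $\mathbf u$ spans $\ext^R(\mf u\cap\mf p)$ and $R=\dim(\mf u\cap\mf p)$. The space $H^*(Y_X)$ consists of the $(\mf l\cap\mf k)$-invariant alternating forms on $\mf l\cap\mf p$. The isomorphism $H^{q-R}(Y_X)\cong C^q(X)$ of \cite[Theorem 5.5]{VZ} sends $\xi$ to the unique cochain $\eta_\xi$ with
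\begin{equation}\label{eqeta}
\eta_\xi(\mathbf u\wedge y\otimes e)=\xi(y)\,v,\qquad y\in\ext(\mf l\cap\mf p).
\end{equation}

\subsection{Induction from unitary modules}

Let $Q=MN$ be a parabolic. Let $\sigma=A_{\mf q_M}(\lambda_M)$ be an essentially unitary irreducible $(\mf m,K_M)$-module, with exponent $\nu$ and pair $(\mf h,\gamma)$. Write $\mf q_M=\mf l_M\oplus\mf u_M$, and form $\Psi$ using all the roots of $\mf g$. We show that, for the purposes of the Langlands classification, $\sigma$ behaves as if it were tempered modulo the center.

\begin{lemma}\label{lemsign}
If $\alpha\in\Psi\setminus\Psi_M$, then $\langle\nu,\alpha\rangle>0$.
\end{lemma}

\begin{proof}
The weight $\gamma$ takes the value $1$ on the simple coroots of $\mf l_M$. Since it is regular and integral for $\mf g$, these coroots are simple for $\mf g$. Hence the Weyl group of $\mf l_M$ permutes the positive roots of $\mf g$ outside $\mf l_M$. The average $\gamma'$ of $\gamma$ under this group is therefore positive on all of them, and in particular on $\alpha$ and $-\theta\alpha$. Now $\gamma'$ is $\gamma$ minus the half sum of the positive roots of $\mf l_M$, so $\gamma'|_{\mf a}=\nu$ by \eqref{eqgamma}. Thus $2\langle\nu,\alpha\rangle=\langle\gamma',\alpha-\theta\alpha\rangle>0$.
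\end{proof}

\begin{proposition}\label{proplanglands}
If $\nu$ is antidominant for $Q$, then every irreducible submodule of $\Ind_Q^G\sigma$ has the pair $(\mf h,\gamma)$.
\end{proposition}

\begin{proof}
Apply (L1) to $\sigma$ and induce in stages. The submodule embeds in a standard module for $(\mf h,\gamma)$, induced from some $P_1$. The nilradical of $P_1$ is the sum of $\mf n$ and a nilradical in $\mf m$ for which $\gamma|_{\mf a}$ is antidominant. It contains no root of $\Psi_M$, and by Lemma \ref{lemsign} it contains no other root of $\Psi$. The same is true of a parabolic $P_2$ for which $\gamma|_{\mf a}$ is antidominant.

So no root of $\Psi$ vanishes on a wall separating the chambers of $P_1$ and $P_2$. By (L3), the two standard modules of the Levi subgroup attached to such a wall are irreducible. They have the same character, so they are isomorphic. Following a minimal gallery, we find that the modules induced from $P_1$ and $P_2$ are isomorphic. Now apply (L1).
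\end{proof}

\subsection{Restriction of cochains}

We keep $Q$, $\sigma$ and $(\mf h,\gamma)$, with no condition on $\nu$.

\begin{theorem}\label{thmlocal}
Let $X$ be essentially unitary and irreducible with $\|X\|=\|\sigma\|$. Let $\ell:X\to\sigma\otimes e^{\rho_Q}$ be a nonzero map of $(\mf m+\mf n,K_M)$-modules.
\begin{enumerate}
\item The pair of $X$ is $(\mf h,\gamma)$. Thus $\sigma$ determines $X$. Moreover $\ell$ is unique up to a scalar.
\item No root of $\Psi$ occurs in $\mf n$.
\end{enumerate}
Let $P=M_PN_P$ contain $Q$, and let $\chi$ be the infinitesimal character of $\mf m_P$ represented by $\gamma$. Write $c_\xi$ for the restriction of $\ell\circ\eta_\xi$ to $\ext\mf p_{M_P}\otimes F_\chi\subset\ext\mf p\otimes E$.
\begin{enumerate}[start=3]
\item We have $c_\xi=0$ if and only if $\xi$ vanishes on $\ext(\mf l\cap\mf p_{M_P})$.
\item If the vector $a$ dual to $\rho(\Psi\setminus\Psi_{M_P})$ is central in $\mf m_P$, then $\iota_ac_\xi=0$.
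\end{enumerate}
\end{theorem}

\begin{proof}
By Frobenius reciprocity $X$ embeds in $\Ind_Q^G\sigma$, and so in a standard module for $(\mf h,\gamma)$. By (L2) this is the pair of $X$. We form $\mf q$, $x$, $\mu$ and $v$ from it.

Note that $x$ lies in $\mf k\cap\mf m$ and centralizes $\mf l_M$. A root of $\mf l\cap\mf m$ outside $\mf l_M$ is imaginary and hence compact. So $\mf u_M\cap\mf p=\mf u\cap\mf p_M$, and $x$ is positive on this space and nonnegative on $\mf u_M$. We have
\[
\mu(x)=\gamma(x)+\tfrac12\tr(x|\mf u\cap\mf p)-\tfrac12\tr(x|\mf u\cap\mf k).
\]
The same formula, with $\mf u\cap\mf m$ in place of $\mf u$, computes $\mu_M(x)$ for the lowest $K_M$-type $\mu_M$ of $\sigma$. Both $\mf p/\mf p_M$ and $\mf k/(\mf k\cap\mf m)$ are isomorphic to $\mf n$ under $K_M$, so $\mu_M(x)=\mu(x)$. On every other $K_M$-type of $\sigma$, then, $x$ has an eigenvalue greater than $\mu(x)$. This proves the following.
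\begin{quote}
$(*)$ Let $W$ be a $K_M$-module on which all eigenvalues of $x$ are at most $\mu(x)$. Any $K_M$-map $W\to\sigma$ lands in the lowest $K_M$-type, and is determined by its restriction to the $\mu(x)$-eigenspace.
\end{quote}
Since $X\to\Ind_Q^G\sigma$ is injective, $\ell(V_\mu)\neq0$. By $(*)$, the vector $\ell(v)$ is nonzero and spans the $\mu(x)$-eigenspace of the lowest $K_M$-type. This holds for every nonzero $\ell$, which proves (a).

Next, $c=\ell\circ\eta_1$ is a cocycle of degree $R$ for $(\mf m+\mf n,K_M)$. Let $z$ lie in the split center of $\mf m$. By $(*)$ and \eqref{eqtop} there are no nonzero cochains of degree $R-1$, so $\iota_zc=0$. Cartan's formula now shows that $c$ commutes with $z$. Evaluating on $\mathbf u\otimes e$, where $c$ takes the value $\ell(v)\neq0$, gives
\[
(\gamma+\rho_Q)(z)=(\lambda+2\rho(\mf n\cap\mf u))(z).
\]
Complex conjugation preserves $\mf n$ and exchanges $\mf u$ with its opposite. Hence $\rho_Q=\rho(\mf n\cap\mf l)+2\rho(\mf n\cap\mf u)$ on $\mf a$. With \eqref{eqgamma} we obtain $(\rho(\Psi)+\rho(\mf n\cap\mf l))(z)=0$. The left side is the sum of $\alpha(z)$ over those $\alpha\in\Psi$ which occur in $\mf n$. Taking $z$ positive on $\mf n$ proves (b).

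By (b), the positive roots in $\mf n_P$ are exactly those of $\mf n_P\cap\mf u$. So the highest weight line of $F_\chi$ is $\ext^{\mathrm{top}}(\mf n_P\cap\mf u)\otimes e$. This line is stable under $\mf q\cap\mf m_P$, and is therefore the whole top eigenspace of $x$ in $F_\chi$. Consequently the $\mu(x)$-eigenspace in $\ext\mf p_{M_P}\otimes F_\chi$ is $\mathbf u\wedge\ext(\mf l\cap\mf p_{M_P})\otimes e$. Now (c) follows from $(*)$ and \eqref{eqeta}.

For the same reason, (d) follows once we show that $\xi(a\wedge y)=0$ for $y\in\ext(\mf l\cap\mf p_{M_P})$. Choose a real orthonormal basis $Z_i$ of $\mf n_P\cap\mf l$, consisting of eigenvectors for the split center of $\mf m_P$. Write $Z^\pm=Z\pm\theta Z$. The vector $a'=\sum_i[Z_i^+,Z_i^-]$ lies in $\mf l\cap\mf p_{M_P}$, and its inner product with an element $b$ of this space is $2\tr(\ad b|\mf n_P\cap\mf l)$. By (b), $a'=-4a$. For real $b$ the operator $\ad b$ is symmetric, so
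\[
\sum_iZ_i^-\wedge[Z_i^+,b]=-\sum_iZ_i^-\wedge[b,Z_i]^-=0 .
\]
Therefore $a'\wedge y=\sum_iZ_i^+\cdot(Z_i^-\wedge y)$, and the invariant form $\xi$ vanishes on this.
\end{proof}

\section{Constant terms and Eisenstein series}\label{secglobal}

\subsection{Preliminaries on cuspidal support}

We return to $\cG$. Fix a minimal parabolic $\Q$-subgroup $\cP_0=\cM_0\cN_0$ and a maximal compact subgroup of $\cG(\A)$ in good position, with $\theta=-1$ on $\mf a_{\cM_0}$. All parabolic and Levi subgroups will contain $\cM_0$. Recall that $\cG(\R)=\cP_0(\R)K$, and likewise for Levi subgroups. We define $\phi_{\cP,\chi}$ as in the introduction, for any parabolic $\cP$, using generalized eigenspaces. Everything in this subsection also applies to Levi subgroups in place of $\cG$.

A \emph{cuspidal pair} $(\cM,\tau)$ is a Levi subgroup with an irreducible cuspidal representation, whose infinitesimal character we assume lies over that of $E$. Write $\tau=\pi\otimes e^\nu$ with $\pi$ unitary and $\nu\in\mf a_\cM$, and put $\tau^*=\pi\otimes e^{-\nu}$. For a parabolic $\cQ$ with Levi $\cM$, let $\phi_{\cQ,\tau}$ be the generalized $\tau$-component of the cuspidal part of the constant term. We have $\cA=\bigoplus\cA_\tau$, summed over conjugacy classes of cuspidal pairs, and a form is determined by its cuspidal components \cite[I.3, III.2.6]{MW}. For $\cP\supset\cM$, let $\chi_\tau$ denote the infinitesimal character of $\mf m_\cP$ determined by $\tau_\infty$.

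\begin{lemma}\label{lemregular}
\begin{enumerate}
\item Let $\phi\in\cA_\tau$. If $\phi_{\cP,\chi}\ne0$, then after conjugation $\cP\supset\cM$ and $\chi=\chi_\tau$. The form $\phi_{\cP,\chi_\tau}$ has cuspidal support $(\cM,\tau)$ on $\cM_\cP$. Distinct $\cQ$ with Levi $\cM$ give nonconjugate pairs $(\cQ,\tau)$.
\item For $\phi\in\cA^2$, the center of $U(\mf m_\cP)$ acts semisimply on the constant term $\phi_\cP$.
\item The space $\cA^2$ is the orthogonal sum of the $\cA^2_\tau=\cA^2\cap\cA_\tau$, and $\cA^2_\tau=\cA^2_{\tau^*}$.
\end{enumerate}
\end{lemma}

\begin{proof}
View infinitesimal characters as orbits of regular semisimple elements of $\mf g^*$. The stabilizer of such an element is a maximal torus. So if two cuspidal pairs inside $\cM_\cP$ give the same infinitesimal character of $\mf m_\cP$, any element of $\cG(\Q)$ conjugating one to the other lies in $\cM_\cP$. This gives (a). Part (b) holds because the map from infinitesimal characters of $\mf m_\cP$ to those of $\mf g$ is unramified over a regular point.

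The decomposition in (c) follows from Langlands' criterion \cite[I.4.11]{MW}. Let $f$ be a bounded, holomorphic, conjugation invariant function on the set of all cuspidal pairs with real exponent in a large ball. Multiplying the data of pseudo-Eisenstein series by $f$ defines a bounded operator on $L^2$, whose adjoint is the operator attached to $\tau\mapsto\overline{f(\tau^*)}$ \cite[III.1]{MW}. Pairing with pseudo-Eisenstein series and using (b), we see that it acts on $\cA^2_\tau$ by $f(\tau)$. Such functions separate conjugacy classes. So $\cA^2_\tau$ is orthogonal to $\cA^2_{\tau'}$ unless $\tau'$ is conjugate to $\tau^*$, and (c) follows.
\end{proof}

Fix $(\cM,\tau)$. The parabolic subgroups $\cP\supset\cM$ correspond to the facets of the root arrangement in $\mf a_\cM$. Let $C_\cP$ be the \emph{closed} facet of $\cP$. It is a simplicial cone spanning $\mf a_\cP$, and any two of its vectors have nonnegative inner product. Write $y=y_\cP+y^\cP$ for the orthogonal decomposition of $y\in\mf a_\cM$ with $y_\cP\in\mf a_\cP$. For $\phi\in\cA_\tau$ define
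\[
\Sigma(\phi)=\bigcup_{\phi_{\cQ,\tau}\neq0}C_\cQ\subset\mf a_\cM .
\]
By Lemma \ref{lemregular}(a), we have $\phi_{\cP,\chi_\tau}\neq0$ if and only if $C_\cP\subset\Sigma(\phi)$.

Call such a $\cP$ \emph{discrete for $\phi$} if $\langle\nu,\varpi^\cP\rangle<0$ whenever $\varpi\notin\mf a_\cP$ spans an edge of a chamber $C_\cQ\subset\Sigma(\phi)$ containing $C_\cP$. By Langlands' criterion, this means that $\phi_{\cP,\chi_\tau}$ is square integrable on $\cM_\cP$ modulo the center. In particular a nonzero $\phi$ is square integrable if and only if $\cG$ is discrete for it.

\begin{lemma}\label{lemconvex}
Let $0\neq\phi\in\cA_\tau$.
\begin{enumerate}
\item Some $\cP$ is discrete for $\phi$ and satisfies $\nu_\cP\in C_\cP$.
\item If $\phi$ is square integrable and $\cM\neq\cG$, then some maximal parabolic is discrete for $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ be a point of $\Sigma(\phi)$ nearest to $\nu$. Choose $C_\cP\subset\Sigma(\phi)$ of largest dimension subject to $\nu_\cP=y\in C_\cP$. The smallest facet containing $y$ has these properties, so the choice is possible. For $\varpi$ as in the definition, $y+t\varpi$ lies in $\Sigma(\phi)$ for $t\geq0$. Hence $\langle\nu,\varpi^\cP\rangle=\langle\nu-y,\varpi\rangle\leq0$. If equality held, the facet spanned by $C_\cP$ and $\varpi$ would contradict our choice. This proves (a).

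For (b), choose a unit edge vector $\varpi$ in $\Sigma(\phi)$ with $\langle\nu,\varpi\rangle$ as large as possible, and let $\cR$ be the corresponding maximal parabolic. For any other unit edge vector $\varpi'$ in $\Sigma(\phi)$,
\begin{equation}\label{eqedge}
\langle\nu,\varpi'^{\,\cR}\rangle=\langle\nu,\varpi'\rangle-\langle\varpi,\varpi'\rangle\langle\nu,\varpi\rangle\leq(1-\langle\varpi,\varpi'\rangle)\langle\nu,\varpi\rangle<0 .
\end{equation}
So $\cR$ is discrete.
\end{proof}

\subsection{Square integrable forms}

The restriction of $\tau_\infty$ to $M=\cM(\R)^\circ$ is a finite sum of essentially unitary irreducible modules $\sigma$ with exponent $\nu$. They are conjugate under a maximal compact subgroup of $\cM(\R)$. Let $(\mf h,\gamma)$ be the pair of one of them, and let $\Psi_\tau$ be the set of nonzero restrictions to $\mf a_\cM$ of the roots in $\Psi$. Neither $\Psi_\tau$ nor $\|\sigma\|$ depends on the choice. The Hermitian dual of $\sigma$ has the pair $(\mf h,\theta\gamma)$, so
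\begin{equation}\label{eqdual}
\Psi_{\tau^*}=-\Psi_\tau .
\end{equation}

For $\cP\supset\cM$, let $\Psi_\tau^\cP$ be the set of elements of $\Psi_\tau$ which vanish on $\mf a_\cP$. Let $\cA^2_\tau(\cM_\cP)$ be the space of automorphic forms on $\cM_\cP$ with cuspidal support $(\cM,\tau)$ which transform under $\mf a_\cP$ by $\nu_\cP$ and are square integrable modulo the center. It is nonzero if $\cP$ is discrete for some form.

\begin{theorem}\label{thmstructure}
Suppose that $\cA^2_\tau(\cM_\cP)\neq0$.
\begin{enumerate}
\item Every irreducible $(\mf m_\cP,K_{M_\cP})$-submodule $X$ of it has $\|X\|=\|\sigma\|$.
\item The elements of $\Psi_\tau^\cP$ are nonpositive on $\Sigma(\phi)$, for every $\phi\in\cA^2_\tau(\cM_\cP)$.
\item We have $\gamma|_{\mf a}=\nu_\cP+\rho(\Psi_{M_\cP})$, and $\langle\nu_\cP,\alpha\rangle>0$ for all $\alpha\in\Psi_\tau\setminus\Psi_\tau^\cP$.
\item The common kernel of $\Psi_\tau^\cP$ in $\mf a_\cM$ is $\mf a_\cP$.
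\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $\dim\mf a_\cM-\dim\mf a_\cP$. Part (a) is clear if $\cM_\cP=\cM$. Otherwise Lemma \ref{lemconvex}(b) gives a maximal parabolic $\cR\cap\cM_\cP$ of $\cM_\cP$, with $\cR\subset\cP$, which is discrete for some vector of $X$. The exponent $\nu_\cR$ is strictly antidominant for it, by square integrability. By Lemma \ref{lemregular}(b), the constant term embeds $X$ in the module induced from some irreducible $X'\subset\cA^2_\tau(\cM_\cR)$. Proposition \ref{proplanglands} and induction give $\|X\|=\|X'\|=\|\sigma\|$.

A nonzero cuspidal constant term of $X$ yields a map $\ell$ as in Theorem \ref{thmlocal}, for the group $M_\cP$ and one of the constituents $\sigma$. Part (b) of that theorem gives (b). Part (a) of it shows that $X$ has the pair of $\sigma$. So (c) follows from \eqref{eqgamma} and Lemma \ref{lemsign}, applied to $X$.

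For (d), we may again assume $\cM_\cP\neq\cM$. By induction the common kernel lies between $\mf a_\cP$ and $\mf a_\cR$, whose dimensions differ by one. By (c), $\nu^\cP$ is a linear combination of elements of $\Psi^\cP_\tau$. It does not vanish on $\mf a_\cR$, so the common kernel is $\mf a_\cP$.
\end{proof}

Constant terms of a square integrable form need not be square integrable. The next result will let us work only with those that are.

\begin{corollary}\label{cordiscrete}
Let $\phi\in\cA^2_\tau$, and let $\cP$ be maximal with $C_\cP\subset\Sigma(\phi)$. Then there is a maximal parabolic $\cR$, discrete for $\phi$, with $\Psi_\tau^\cP\subset\Psi_\tau^\cR$. Moreover $\phi'_{\cR,\chi_\tau}$ is square integrable modulo the center for every $\phi'\in\cA^2_\tau$.
\end{corollary}

\begin{proof}
Let $Z$ be the common kernel of $\Psi_\tau^\cP$. Among the unit edge vectors in $\Sigma(\phi)\cap Z$, choose $\varpi$ with $\langle\nu,\varpi\rangle$ largest. Let $\cR$ be its parabolic, so that $\Psi_\tau^\cP\subset\Psi_\tau^\cR$. Lemma \ref{lemconvex}(a), applied in $\cM_\cR$, gives $\cR'\subset\cR$ which is discrete for $\phi$ and such that $\nu_{\cR'}^\cR=y^\cR$ for some $y\in C_{\cR'}$.

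For $\alpha\in\Psi_\tau^\cR$ we have $\langle\nu_{\cR'},\alpha\rangle=\langle y,\alpha\rangle\leq0$, by Theorem \ref{thmstructure}(b) for $\cG$. By part (c) for $\cR'$, it follows that $\alpha$ vanishes on $\mf a_{\cR'}$. Thus $\mf a_{\cR'}\subset Z$. If $C_{\cR'}$ had a second unit edge vector $\varpi'$, then \eqref{eqedge} would hold for it. But $\langle\nu,\varpi'^{\,\cR}\rangle=\langle y^\cR,\varpi'^{\,\cR}\rangle\geq0$, since both vectors lie in one closed facet for $\cM_\cR$. Hence $\cR'=\cR$.

By Theorem \ref{thmstructure}(c), $\nu^\cR$ is a combination of the elements of $\Psi_\tau^\cR$ with positive coefficients. These elements are nonpositive on $\Sigma(\phi')$ and have common kernel $\mf a_\cR$. This gives the last assertion.
\end{proof}

\subsection{Residues from maximal parabolic subgroups}

Let $\cR\supset\cM$ be maximal, and suppose that $\cA^2_\tau(\cM_\cR)\neq0$ and $0\neq\nu_\cR\in C_\cR$. For $\psi\in\Ind_{\cR(\A)}^{\cG(\A)}\cA^2_\tau(\cM_\cR)$, let $\Eis(\psi,s)$ be the Eisenstein series of the flat section $\delta_\cR^s\psi$. It is meromorphic in $s$, and its Laurent coefficients are automorphic forms \cite{MW,BL}.

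\begin{proposition}\label{propresidue}
Let $\phi$ be a Laurent coefficient of $\Eis(\psi,s)$ at $s=0$.
\begin{enumerate}
\item We have $\phi\in\cA_\tau$, and the elements of $\Psi_\tau^\cR$ are nonpositive on $\Sigma(\phi)$.
\item The form $\phi_{\cR,\chi_\tau}$ is the corresponding Laurent coefficient of $\delta_\cR^s\psi$.
\item If $\phi$ is the coefficient of a negative power of $s$, then $\phi\in\cA^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the formula for constant terms in \cite[II.1.7]{MW} and \cite[\S6]{BL}. Up to conjugacy, the cuspidal components of $\Eis(\psi,s)$ are indexed by the parabolics $\cQ$ with Levi $\cM$. Put $\cQ_0=(\cQ\cap\cM_\cR)\cN_\cR$. The term for $\cQ$ is the image of $\delta_\cR^s\psi_{\cQ_0,\tau}$ under the standard intertwining operator from $\cQ_0$ to $\cQ$. By Lemma \ref{lemregular}(a), distinct terms remain distinct at $s=0$. So $\phi_{\cQ,\tau}$ is a Laurent coefficient of this one term. It vanishes unless $\psi_{\cQ_0,\tau}\neq0$, and so (a) follows from Theorem \ref{thmstructure}(b). If $\cQ\subset\cR$ the operator is the identity, which gives (b).

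Let $\phi\neq0$ be as in (c), and choose $\cP$ by Lemma \ref{lemconvex}(a). As $\nu_\cP\in\Sigma(\phi)$, we have $\langle\nu_\cP,\alpha\rangle\leq0$ for all $\alpha\in\Psi_\tau^\cR$. Theorem \ref{thmstructure}(c) gives $\Psi_\tau^\cR\subset\Psi_\tau^\cP$, and then (d) gives $\mf a_\cP\subset\mf a_\cR$. Since $\nu_\cP\in C_\cP$, either $\cP=\cR$ or $\cP=\cG$. But $\phi_{\cR,\chi_\tau}=0$ by (b). So $\cG$ is discrete for $\phi$.
\end{proof}

\section{A Stokes formula}\label{secstokes}

Fix a neat open subgroup $K_f$ of our maximal compact subgroup of $\cG(\A_f)$. Until the examples, all functions are $K_f$-invariant; our theorems follow by passing to the limit. Cochains are then $E^\vee$-valued differential forms on the oriented manifold $S=\cG(\Q)\backslash\cG(\A)/KK_f$, and $\cH^*$ is finite dimensional. We may assume $\cA^2\neq0$. Then $E$ has the infinitesimal character of a unitary module, so it carries an invariant nondegenerate Hermitian form. With it we define the intersection pairing
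\[
\langle\omega,\eta\rangle=\int_S\omega\wedge\bar\eta .
\]

\subsection{Projectors and homotopies}\label{secproj}

Let $\alpha_1,\dots,\alpha_r$ be the simple $\Q$-roots. For $I\subset\{1,\dots,r\}$, let $\cP_I=\cM_I\cN_I$ be the standard parabolic whose Levi factor omits the $\alpha_i$ with $i\in I$. Let $\cA_J$ be the space of automorphic forms on $\cN_J(\A)\cM_J(\Q)\backslash\cG(\A)$ with the generalized infinitesimal character of $E$. We write $c\mapsto c_J$ for the constant term along $\cP_J$.

Suppose $I\subset J$. Let $V$ be the space of restrictions of $\cA_J$ to $\cM_I(\R)\times\cG(\A_f)$, and put $K_I=K\cap\cM_I(\R)$. Frobenius reciprocity gives
\begin{equation}\label{eqframe}
C^*(\cA_J)=\Hom_{K_I}\bigl(\ext\mf p_{M_I}\otimes\ext\mf n_I\otimes E,\ V\bigr).
\end{equation}
Up to signs, the differential is the sum of the $(\mf m_I,K_I)$-differential and the transpose of $\partial$. Decompose $V=\bigoplus V_\chi$, where $V_\chi$ has the generalized infinitesimal character of $F_\chi$. Let $\kappa_{I,\chi}$ be the projection onto the direct summand $\Hom_{K_I}(\ext\mf p_{M_I}\otimes F_\chi,V_\chi)$ of this complex, and put $\kappa_I=\sum_\chi\kappa_{I,\chi}$. For $c\in C^*(\cA)$ and $\cP=\cP_i$ we write $\kappa_{\cP,\chi}c=\kappa_{i,\chi}c_i$. The same definition applies to maximal parabolics which are not standard.

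\begin{lemma}\label{lemhomotopy}
For $I\subset J$ there are operators $h_I$ of degree $-1$ on $C^*(\cA_J)$ with the following properties.
\begin{enumerate}
\item We have $dh_I+h_Id=1-\kappa_I$.
\item The operators $h_I$ and $\kappa_{I,\chi}$ are natural in the $(\mf m_I,K_I)$-module $V$. In particular they commute with constant terms and create no new cuspidal exponents.
\item If $i\in I$, then $\kappa_{i,\chi}$ commutes with $h_I$ and $\kappa_I$, and $\kappa_I\kappa_i=\kappa_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the summand of \eqref{eqframe} belonging to $F'$, use the transpose of Kostant's contraction $\partial^*(\partial\partial^*+\partial^*\partial)^{-1}$, with the appropriate sign. This contraction commutes with $\cM_I$.

Next consider the summand belonging to $F_\chi$ and $V_{\chi'}$, with $\chi\neq\chi'$. Fix $z$ in the center of $U(\mf m_I)$ which kills $F_\chi$ but not $F_{\chi'}$. On the standard projective resolution of the $(\mf m_I,K_I)$-module $F_\chi$, the element $z$ is homotopic to zero. Fix such a homotopy, and compose the induced operator with $z^{-1}$, which is defined on $V_{\chi'}$. On the remaining summands put $h_I=0$. This gives (a) and (b).

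In the description \eqref{eqframe}, $\kappa_{i,\chi}$ is the product of two projections. One projects $V$ onto the sum of the $V_{\chi'}$ with $\chi'$ lying over $\chi$. The other is the orthogonal projection of $\ext\mf n_I\otimes E$ onto $\ext(\mf n_I\cap\mf m_i)\otimes F_\chi$. The latter commutes with $\cM_I$ and $\partial$, and hence with $\partial^*$. By Kostant's theorem for $\mf m_i$, it acts on $F_{\chi'}$ as $1$ or $0$ according as $\chi'$ lies over $\chi$ or not. This proves (c).
\end{proof}

The wedge product and the form on $E$ give an equivariant sesquilinear pairing on $\ext\mf n_\cP\otimes E$, with values in $\ext^{\mathrm{top}}\mf n_\cP$. Under it, $F_\chi$ pairs perfectly with $F_{\chi^*}$ and is orthogonal to the other isotypic components. Here $\chi^*$ is the Hermitian dual of $\chi$, so that $(\chi_\tau)^*=\chi_{\tau^*}$.

\subsection{The formula}

For maximal $\cR$, the manifold $\cR(\Q)\backslash\cG(\A)/KK_f$ is the product of $\mf a_\cR$ and the boundary face $\partial_\cR$. Call a form in the image of $\kappa_{\cR,\chi}$ \emph{tempered tangential} if it is killed by contraction with $\mf a_\cR$, and its coefficients are eigenfunctions of $\mf a_\cR$ which are square integrable on $\cM_\cR$ modulo the center. If $\beta$ and $\beta'$ are such forms for $\chi^*$ and $\chi$, then $\beta\wedge\bar\beta'$ is the pullback of an integrable form on $\partial_\cR$.

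\begin{proposition}\label{propstokes}
Let $\vartheta\in C^{q-1}(\cA)$ be such that $\omega=d\vartheta$ lies in $\cH^q$, and let $\eta\in\cH^{n-q}$. Call a boundary type $(\cP,\chi)$ active if $\kappa_{\cP,\chi^*}\vartheta$ and $\kappa_{\cP,\chi}\eta$ are both nonzero.
\begin{enumerate}
\item If no type is active, then $\langle\omega,\eta\rangle=0$.
\item Suppose that $(\cR,\chi)$ is the only active type up to conjugacy, and that these two forms are tempered tangential for it. Then
\[
\langle\omega,\eta\rangle=\int_{\partial_\cR}\kappa_{\cR,\chi^*}\vartheta\wedge\overline{\kappa_{\cR,\chi}\eta}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: cutoff functions.} Let $H_0$ be the Harish-Chandra map of $\cP_0$. Let $\mf S$ be a set of the form $\{g:\alpha_i(H_0(g))\geq-t\text{ for all }i\}$ which maps onto $S$. Suppose that $g$ and $g_0g$ lie in $\mf S$, with $g_0\in\cG(\Q)$. By reduction theory \cite[\S2.1]{Fr98}, $H_0(g_0g)-H_0(g)$ is bounded, and $g_0\in\cP_i(\Q)$ once $\alpha_i(H_0(g))$ is large.

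For a point of $S$, take the supremum of $\alpha_i\circ H_0$ over its representatives in $\mf S$. Smooth this function by right convolution with a bi-$K$-invariant bump function, and add a constant. We obtain smooth functions $u_i\geq1$ on $S$ with bounded differentials, and $u_i=\alpha_i\circ H_0+O(1)$ on $\mf S$. Where $u_i$ is large, all of these functions are $\cN_i(\A)$-invariant. Where the $u_i$ with $i\in J$ are all large, elements of $C^*(\cA_J)$ descend to forms on $S$. Put $u=\sum u_i$ and $\varphi_T=\varphi(u-T)$, where $\varphi$ is smooth, equal to $0$ on $(-\infty,0]$, and equal to $1$ on $[1,\infty)$.

The standard simplex is covered by the open sets $\{y:\min_{i\in I}y_i>\max_{i\notin I}y_i\}$ for $I\neq\emptyset$, where an empty maximum is $0$. Take a subordinate partition of unity $b_I$. Fix a large $T_0$ and put
\[
t_I=\varphi_{T_0}\cdot b_I(u_1/u,\dots,u_r/u).
\]
There is $\epsilon>0$ such that $u_i\geq\epsilon u$ on the support of $t_I$, for all $i\in I$. The sets $I$ such that a given point lies in the support of $t_I$ form a chain under inclusion, which we call the \emph{flag} of the point.

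\textit{Step 2: a modification of automorphic forms.} Let $\Omega_J$ be the span of those monomials in the $t_I$ and $dt_I$ for which the union of the indices $I$ is $J$. Form the complex $\mc D=\bigoplus_J\Omega_J\otimes C^*(\cA_J)$. Its summand for $J=\emptyset$ is $C^*(\cA)$, and $\zeta\otimes c\mapsto\zeta\wedge c$ is a chain map from $\mc D$ to forms on $S$. For $\zeta\otimes c$ in the summand for $J$, define
\[
h(\zeta\otimes c)=(-1)^{\deg\zeta}\sum_{I\neq\emptyset}t_I\zeta\otimes h_Ic_{I\cup J},\qquad B=1-dh-hd .
\]
For $c\in C^*(\cA)$, let $c^\flat$ be the form on $S$ given by $B^{r+1}c$. It has moderate growth, and $(dc)^\flat=d(c^\flat)$.

We have $1-B^{r+1}=dh'+h'd$, with $h'=h(1+B+\dots+B^r)$. Suppose $c\in\cH^*$. By Lemma \ref{lemhomotopy}(b), all cuspidal exponents occurring in $h'c$ and $B^{r+1}c$ satisfy Langlands' inequalities for $\cG$. So these forms are square integrable \cite[I.4.1]{MW}, and $c-c^\flat$ has a square integrable primitive. Applying Stokes' theorem with the cutoffs $1-\varphi_T$, we get
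\begin{equation}\label{eqlimit}
\langle\omega,\eta\rangle=\int_S\omega^\flat\wedge\overline{\eta^\flat}=\lim_{T\to\infty}\int_Sd\varphi_T\wedge\vartheta^\flat\wedge\overline{\eta^\flat}.
\end{equation}

\textit{Step 3: the modified forms near infinity.} Consider the points with $u>T_0+1$ which have a given flag $\mc F$. Let $I_0$ and $J$ be the smallest and largest members of $\mc F$. At these points, a form in $\cA_{J'}$ with $J'\subset J$ differs from its constant term along $\cP_J$ by $O(e^{-Nu})$ for every $N$ \cite[I.2.10]{MW}. Such errors do not affect \eqref{eqlimit}. Up to them, Lemma \ref{lemhomotopy}(a) and (b) show that $c^\flat$ is given by $B_{\mc F}^{r+1}c_J$, where
\[
B_{\mc F}(\zeta\otimes c)=\sum_{I\in\mc F}\bigl(t_I\zeta\otimes\kappa_Ic-(\zeta\wedge dt_I)\otimes h_Ic\bigr).
\]
Choose any $i\in I_0$. By Lemma \ref{lemhomotopy}(c), $B_{\mc F}$ commutes with each $\kappa_{i,\chi}$, and on the kernel of $\kappa_i$ only its terms involving $dt_I$ survive. Since $\mc F$ has at most $r$ members, $B_{\mc F}^{r+1}$ vanishes on that kernel. So $c^\flat$ is given by $\sum_\chi B_{\mc F}^{r+1}(\kappa_{\cP_i,\chi}c)_J$, and the term for $\chi$ factors through $\ext\mf p_{M_i}\otimes F_\chi$. Here we use that the $dt_I$ vanish on $\mf n_i$, as does $d\varphi_T$. By the orthogonality of the $F_\chi$, the integrand in \eqref{eqlimit} becomes
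\begin{equation}\label{eqintegrand}
\sum_\chi d\varphi_T\wedge B_{\mc F}^{r+1}(\kappa_{\cP_i,\chi^*}\vartheta)_J\wedge\overline{B_{\mc F}^{r+1}(\kappa_{\cP_i,\chi}\eta)_J}.
\end{equation}
Only active types contribute. This proves (a).

\textit{Step 4: the active face.} In (b) we may take $\cR=\cP_i$. If $I_0$ contains an index other than $i$, then using that index in \eqref{eqintegrand} shows that $\mc F$ contributes nothing. So suppose $I_0=\{i\}$.

By Lemma \ref{lemhomotopy}(b), the form \eqref{eqintegrand} is bounded by $\delta_\cR$ times a fixed sum of products of two square integrable functions on a Siegel set of $\cM_\cR(\A)^1$. The factor $\delta_\cR$ cancels against the Haar measure. The condition $T\leq u\leq T+1$ confines the $\mf a_\cR$-coordinate to an interval of bounded length. If $J\neq\{i\}$, then $u_k\geq\epsilon T$ for some $k\neq i$. The contribution of $\mc F$ is then the tail of a convergent integral, and tends to zero.

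If $J=\{i\}$, the integrand is exactly $d\varphi_T\wedge\kappa_{\cR,\chi^*}\vartheta\wedge\overline{\kappa_{\cR,\chi}\eta}$. Above a fixed point of $\partial_\cR$, the $u_k$ with $k\neq i$ stay bounded as $u\to\infty$. So for large $T$ the whole segment $T\leq u\leq T+1$ has this flag, and $d\varphi_T$ has integral $1$ along it. Dominated convergence gives (b).
\end{proof}

\section{The kernel}

\subsection{The main theorems}

We first compute $\kappa_{\cP,\chi}$ on $\cH^*$. Put $m(X)=\Hom_{\mf g,K}(X,\cA^2)$. Let $c_{\cP,\chi}$ be the map on $m(X)$ given by composition with $\phi\mapsto\phi_{\cP,\chi}$. When it is nonzero, let $\res_{\cP,\chi}$ be restriction of alternating forms from $\mf l\cap\mf p$ to $\mf l(\cP,\chi)\cap\mf p$.

\begin{proposition}\label{propkappa}
If $c_{\cP,\chi}$ is nonzero on $m(X)$, then $\mf l(\cP,\chi)$ is the $\theta$-stable Levi factor of a proper real parabolic subalgebra of $\mf l$. On $\cH^*=\bigoplus_Xm(X)\otimes H^*(Y_X)$, we have
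\[
\ker\kappa_{\cP,\chi}=\bigoplus_X\ker(c_{\cP,\chi}\otimes\res_{\cP,\chi}).
\]
\end{proposition}

\begin{proof}
Take a cuspidal component along $(\cQ,\tau)$, where $\cQ=\cM\cN\subset\cP$ and $\chi_\tau=\chi$. Restrict it to $\cM(\R)\times\cG(\A_f)$, and project to an irreducible constituent. By Lemma \ref{lemregular}(b) this gives a family of maps $\ell:\cA^2\to\sigma\otimes e^{\rho_Q}$, each factoring through one $\cA^2_\tau$.

Automorphic forms are determined by their cuspidal components. Using the Iwasawa decompositions of $\cG(\R)$ and $\cM_\cP(\R)$, we deduce two things. An element of $m(X)$ is killed by $c_{\cP,\chi}$ if and only if it is killed by every $\ell$. And $\kappa_{\cP,\chi}\eta=0$ if and only if every $\ell\circ\eta$ vanishes on $\ext\mf p_{M_\cP}\otimes F_\chi$.

By Theorems \ref{thmstructure}(a) and \ref{thmlocal}(a), a nonzero $\ell$ is supported on a single isotypic component $m(X)\otimes X$. There it has the form $t\otimes\ell_0$, with $t$ a linear form on $m(X)$. After conjugating by $K$, the pair of $X$ is that of $\sigma$, and $\mf l(\cP,\chi)=\mf l\cap\mf m_\cP$. This is the Levi factor of $\mf l\cap(\mf m_\cP+\mf n_\cP)$, which is proper by Theorem \ref{thmstructure}(d) for $\cG$.

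Let $\eta_X$ be the $X$-component of $\eta$. By Theorem \ref{thmlocal}(c), the condition imposed by $\ell$ is $(t\otimes\res_{\cP,\chi})\eta_X=0$. The common kernel of the forms $t$ is $\ker c_{\cP,\chi}$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
\textit{Step 1: the pairing.} For $\phi,\phi'\in m(X)$ we claim that
\begin{equation}\label{eqpairing}
\langle\phi\otimes\xi,\phi'\otimes\xi'\rangle=c\,(\phi,\phi')\int_{Y_X}\xi\wedge\bar\xi' .
\end{equation}
Here $(\phi,\phi')$ is the inner product induced by that of $\cA^2$, and $c\neq0$ depends only on $X$ and the degree. Indeed, the wedge product and the form on $E$ give a nondegenerate $K$-invariant sesquilinear form on $\ext\mf p\otimes E$. Let $\dagger$ denote adjoints for it. The left side of \eqref{eqpairing} is a nonzero constant times $(\phi,\phi')\tr(\eta_\xi\eta_{\xi'}^\dagger)$. The endomorphism $\eta_\xi\eta_{\xi'}^\dagger$ of $V_\mu$ is a scalar, which we compute on $v$. The eigenspaces of $x$ are orthogonal, and on \eqref{eqtop} the form is a nonzero multiple of the wedge pairing of $\ext(\mf l\cap\mf p)$, up to signs. So the claim follows from \eqref{eqeta}. Distinct $X$ are orthogonal, so the pairing on $\cH^*$ is nondegenerate.

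\textit{Step 2: two inclusions.} Let $\cR$ and $\tau$ be as in Proposition \ref{propresidue}. Let $\beta$ be a tempered tangential form in the image of $\kappa_{\cR,\chi_\tau}$, with coefficients induced from $\cA^2_\tau(\cM_\cR)$. It is closed, by \cite[II.3.1]{BW} applied to $\cM_\cR$. Hence
\[
d\Eis(\beta,s)=s\Eis(d\log\delta_\cR\wedge\beta,s).
\]
Let $\vartheta_\beta$ be the constant Laurent coefficient of $\Eis(\beta,s)$ at $s=0$. Then $d\vartheta_\beta$ is the residue of $\Eis(d\log\delta_\cR\wedge\beta,s)$, which lies in $\cH^*$ by Proposition \ref{propresidue}(c). Let $\mc E$ be the span of all the $d\vartheta_\beta$. By Proposition \ref{propstokes}(a),
\[
\mc E\subset\ker j\subset\cH_0^\perp .
\]
To prove (a) and (b), it remains to show that each $\eta\notin\cH_0$ pairs nontrivially with $\mc E$. The maps $\kappa_{\cP,\chi}$ and the space $\mc E$ respect degree and cuspidal support. By Lemma \ref{lemregular}(c), we may therefore assume that $\eta$ is homogeneous and lies in $C^*(\cA^2_\tau)$.

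\textit{Step 3: choosing a face.} There is a maximal $\cP\supset\cM$ with $\kappa_{\cP,\chi_\tau}\eta\neq0$. By Proposition \ref{propkappa} there are $X$ and a linear form $t'$ on $H^*(Y_X)$, factoring through $\res_{\cP,\chi_\tau}$, such that $\phi=(1\otimes t')\eta_X$ satisfies $c_{\cP,\chi_\tau}\phi\neq0$. Apply Corollary \ref{cordiscrete} to a vector in the image of $\phi$. We obtain a maximal $\cR$ with $\cA^2_\tau(\cM_\cR)\neq0$, with $c_{\cR,\chi_\tau}\phi\neq0$, and with $\Psi_\tau^\cP\subset\Psi_\tau^\cR$.

The last condition says that $\mf l(\cP,\chi_\tau)\subset\mf l(\cR,\chi_\tau)$. So $t'$ also factors through $\res_{\cR,\chi_\tau}$, and hence $\kappa_{\cR,\chi_\tau}\eta\neq0$. The coefficients of this form are square integrable by the same corollary. Theorem \ref{thmstructure}(c), for $\cG$ and for $\cR$, gives $\rho(\Psi\setminus\Psi_{M_\cR})=\nu_\cR$, and this vector spans $\mf a_\cR$. Applying Theorem \ref{thmlocal}(d) to each of the maps $\ell$ above, we conclude that $\kappa_{\cR,\chi_\tau}\eta$ is tempered tangential.

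\textit{Step 4: pairing with a residue.} By Lemma \ref{lemregular}(c) for $\cM_\cR$, we have $\cA^2_{\tau^*}(\cM_\cR)=\cA^2_\tau(\cM_\cR)\otimes e^{-2\nu_\cR}$. The Petersson product pairs this space nondegenerately with $\cA^2_\tau(\cM_\cR)$, and $F_{\chi_{\tau^*}}$ pairs perfectly with $F_{\chi_\tau}$. So there is a tempered tangential $\beta$, with coefficients induced from $\cA^2_{\tau^*}(\cM_\cR)$, such that
\begin{equation}\label{eqnonzero}
\int_{\partial_\cR}\beta\wedge\overline{\kappa_{\cR,\chi_\tau}\eta}\neq0 .
\end{equation}
As $\eta$ is square integrable, $-\nu_\cR$ is a nonzero vector of $C_\cR$. Thus Step 2 applies to $\cR$, $\tau^*$ and $\beta$. By Proposition \ref{propresidue}(b), $\kappa_{\cR,\chi_{\tau^*}}\vartheta_\beta=\beta$.

Consider any type which is active for $\vartheta_\beta$ and $\eta$. After conjugation it is $(\cP',\chi_\tau)$ with $\cP'\supset\cM$. Since $\eta_{\cP',\chi_\tau}\neq0$, Theorem \ref{thmstructure}(b) shows that $\Psi_\tau$ is nonpositive on the ray $C_{\cP'}$. Since $(\vartheta_\beta)_{\cP',\chi_{\tau^*}}\neq0$, Proposition \ref{propresidue}(a) and \eqref{eqdual} show that $\Psi_\tau^\cR$ is nonnegative on it. So $\Psi_\tau^\cR$ vanishes there, and $C_{\cP'}=\pm C_\cR$ by Theorem \ref{thmstructure}(d). But $\nu$ is negative on both rays, so $\cP'=\cR$. Proposition \ref{propstokes}(b) and \eqref{eqnonzero} now give $\langle d\vartheta_\beta,\eta\rangle\neq0$. This proves (a) and (b).

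\textit{Step 5: compact supports.} The space $\cH^*$ is the space of square integrable harmonic forms on $S$ \cite{BG}. By Franke's comparison theorem and Poincar\'e duality, $\ker j$ is the annihilator of the harmonic projections of the compactly supported closed forms. By (a), these projections make up $\cH_0$. A compactly supported closed form differs from its projection by an $L^2$-limit of exact forms. Such a limit pairs to zero with the compactly supported cohomology, so the two have the same class in $H^*(S,E^\vee)$. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{C}(a), Proposition \ref{propkappa} and \eqref{eqpairing},
\[
\ker j=\sum_{(\cP,\chi)}(\ker\kappa_{\cP,\chi})^\perp=\bigoplus_X\sum_{(\cP,\chi)}(\ker c_{\cP,\chi})^\perp\otimes(\ker\res_{\cP,\chi})^\perp .
\]
The first factor is $\Hom_{\mf g,K}(X,\cA^2(\cP,\chi))$. An invariant form on a compact symmetric space is exact only if it is zero. So $\ker\res_{\cP,\chi}$ is the kernel of $H^*(Y_X)\to H^*(Y_X(\cP,\chi))$, and its annihilator is $\Cyc_X(\cP,\chi)$. This gives the formula. Finally, $\Cyc_X(\cP,\chi)$ contains the class of a point. It contains no nonzero class of degree $0$, because $Y_X(\cP,\chi)\neq Y_X$.
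\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Put $\tau=\pi\otimes\delta_\cP^{s_0}$. Every nonzero $\phi\in\cA^2_\tau$ has $\Sigma(\phi)=C_{\overline\cP}$. So $\cA^2_\tau$ is contained in $\cA^2(\overline\cP,\chi_\tau)$, and it is orthogonal to the spaces attached to all other types. Thus (a) follows from Theorem \ref{A}.

If $\pi_\infty$ is tempered, then $\Psi_M$ is empty by \eqref{eqgamma}. Hence $\mf l\cap\mf p_M=\mf a=\mf z\oplus\mf a'$, where $\mf a'$ is spanned by the restricted coroots of $\mf l$. The restriction of $\xi\in H^*(Y_X)$ to $\mf a$ is invariant under the restricted Weyl group. An alternating form fixed by a reflection is killed by contraction with its coroot. So the kernel of restriction is $H^{>0}(Y')\otimes\ext\mf z^*$, whose annihilator is $H^{\mathrm{top}}(Y')\otimes\ext\mf z^*$. This is (b). If $\cG(\R)$ has discrete series, then $\mf l$ contains a compact Cartan subalgebra, so $\mf z=0$ and (c) follows.
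\end{proof}

\subsection{Examples}

\begin{example}
The constant functions have multiplicity one and have a nonzero constant term along every $\cP$. The space $Y_X$ is the compact dual of the symmetric space of $\cG$, and the relevant subspaces are the compact duals for the maximal Levi subgroups. In this case Theorem \ref{A} is the theorem of Franke \cite{Fr08}.
\end{example}

\begin{example}
Under the hypotheses of \cite{Mu}, the space $\mf a$ is a line and $\gamma|_{\mf a}=\frac12\alpha$ for a real root $\alpha$. Then \eqref{eqgamma} forces $\Psi=\{\alpha\}$. So $Y_X=S^2$ and $R=\frac n2-1$, and Theorem \ref{B}(c) gives the main theorem of \cite{Mu}. The assumption there that the residue be cohomological holds automatically.

Now replace $\Q$ by a totally real field of degree $g$, and impose the same conditions at each real place. Then $Y_X=(S^2)^g$, and $X$ has cohomology of dimension $\binom gi$ in degree $\frac n2-g+2i$. The classes with $i=g$ vanish and all others survive. Those with $0<i<g$ are interior. For $g\geq3$, some of the surviving classes lie above the middle degree.
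\end{example}

\begin{example}\label{exsp6}
Let $\cG=Sp_6$, so that $n=12$, and consider forms which are unramified at all finite places. Let $\pi$ come from a cuspidal eigenform of level one and weight $k$. Take the Eisenstein series induced from $\pi|\det|^s\otimes\mathbf 1$ on the Levi subgroup $GL_2\times SL_2$. At $s=\frac12$ it has the infinitesimal character of the representation $E$ of highest weight $(\frac k2-3,\frac k2-3,0)$. Its cuspidal support there is $\tau=\pi|\det|^{1/2}\otimes|\cdot|^{-1}$ on $\cM=GL_2\times GL_1$.

We have $\gamma=(\frac k2,1-\frac k2,-1)$ and $\theta(x_1,x_2,x_3)=(-x_2,-x_1,-x_3)$. So $\Psi=\{x_1+x_2,\,-2x_3\}$, which gives $Y_X=S^2\times S^2$ and $R=4$. Let $\xi_1$ and $\xi_2$ be the area forms of the two spheres, in this order. Write the points of $\mf a_\cM$ as $(y_1,y_1,y_2)$. Theorem \ref{thmstructure}(b) confines $\Sigma(\phi)$, for $\phi\in\cA^2_\tau$, to the two chambers
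\[
C'=\{0\leq y_2\leq-y_1\},\qquad C''=\{0\leq-y_1\leq y_2\}.
\]
By the Gindikin--Karpelevich formula, the constant terms of our Eisenstein series for $C'$ and $C''$ are archimedean intertwining operators multiplied by
\[
\frac{L(s-1,\pi)\,\zeta(2s)}{L(s+2,\pi)\,\zeta(2s+1)}\qquad\text{and}\qquad\frac{L(s,\pi)\,\zeta(2s)}{L(s+2,\pi)\,\zeta(2s+1)} .
\]
Neither operator vanishes identically at $s=\frac12$, as one sees from sections supported on the big cell. The second is given there by a convergent integral. The functional equation gives $L(-\frac12,\pi)\neq0$. So there is always a pole, and by Proposition \ref{propresidue} it produces a copy of $X$ in $\cA^2_\tau$. For this copy, $C''\subset\Sigma(\phi)$ if and only if $L(\frac12,\pi)\neq0$.

This is the only copy of $X$ in $\cA^2_\tau$ at level one. Indeed, if $\Sigma(\phi)=C''$, the ray $C'\cap C''$ would be discrete for $\phi$, contradicting Theorem \ref{thmstructure}(d). So the constant term for $C'$ is injective, and uniqueness follows from Theorem \ref{thmlocal}(a) and multiplicity one for $GL_2$.

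Now apply Theorem \ref{A}. The ray $y_2=0$ contributes $\xi_1$ and $\xi_1\xi_2$ to the kernel. The middle ray contributes only $\xi_1\xi_2$. The ray $y_1=0$, when it is present, contributes $\xi_2$ and $\xi_1\xi_2$. So the class in degree $4$ always survives, the classes $\xi_1$ in degree $6$ and $\xi_1\xi_2$ in degree $8$ always vanish, and
\[
j(\xi_2)\neq0\ \text{ in }H^6(Sp_6,E^\vee)\quad\Longleftrightarrow\quad L(\tfrac12,\pi)=0 .
\]
For instance, $\xi_2$ vanishes when $k=12$ and survives when $k=18$.
\end{example}

\end{document}
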